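\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\SBM}{\mathrm{SBM}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\mse}{\mathrm{mse}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{The polynomial-time limit of community detection\\ is a fixed point of belief propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cavity method predicts that, in the stochastic block model (SBM) with constant degrees, the best performance of efficient algorithms is described by a fixed point of belief propagation (BP). This paper proves such a description for all polynomial-time algorithms, with no hardness assumption. There are three results: (i) in every SBM, the optimal polynomial-time error for estimating the edge probabilities is the error of a BP fixed point, and the same holds for the accuracy of list recovery of the communities; (ii) an algorithm that knows neither the parameters nor the number of communities matches every algorithm of a given polynomial running time, and improves it to the next fixed point; (iii) in the symmetric SBM with many communities and large constant degree, efficient recovery below the Kesten--Stigum threshold is all-or-nothing: any constant advantage over guessing, obtained with inverse-polynomial probability, yields near-perfect recovery at a slightly larger signal. The results do not say which fixed point is the polynomial-time one.
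\end{abstract}

\section{Introduction}
This paper studies how well communities can be recovered in polynomial time in the general stochastic block model with constant degrees. Abbe and Sandon \cite{AS15} asked for algorithms that are at once efficient, optimal, and agnostic to the parameters. They obtained these for exact and almost exact recovery, where the degrees diverge. For constant degrees, they obtained the optimal scaling of the error as the degrees become large.

The exact limit at constant degrees is harder to describe, because efficient algorithms are not expected to reach the information-theoretic optimum. Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ} predicted that both limits are read from one distributional equation, the BP recursion. Efficient algorithms should stop at the solution reached from an uninformative start, while the Bayes estimator may correspond to a better one. In particular, in the symmetric model no efficient algorithm should beat guessing below the Kesten--Stigum (KS) threshold.

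A proof of a gap between the two limits would imply $\mathrm P\neq\mathrm{NP}$. One can still ask whether BP says anything about arbitrary efficient algorithms. Could their limit lie strictly between two solutions? Could one gain a small advantage below the KS threshold and be unable to get further? We answer the first question negatively for every SBM, and the second, up to an arbitrarily small change in the signal, for many communities and large degrees.

\subsection{Related results on the limits of recovery}
Weak recovery is efficiently solvable above the KS threshold \cite{Mas,MNS18,AS18}. The threshold is information-theoretically tight for two symmetric communities \cite{MNS15}, and a recent preprint establishes this for three \cite{OAI}. It is not tight for many communities \cite{AS18,BMNN}. BP with a suitable initialization is optimal for two symmetric communities \cite{MNS16,YP}. These results determine the polynomial-time limit when it coincides with the information-theoretic one.

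The closest results to ours concern the true posterior. After a few labels are revealed, its marginals satisfy the BP recursion \cite{Mon,CKPZ,DM}. We prove the analogous statement for what can be computed in polynomial time.

\subsection{Restricted algorithms and reductions}
Low-degree polynomials fail below the KS threshold \cite{SW}, and do not beat approximate message passing in the spiked Wigner model \cite{MW,FJSW}. These results select a fixed point, for a restricted class of estimators. Hardness of weak recovery for general algorithms has been deduced from forms of the low-degree conjecture \cite{DHSS,Li}.

In cryptography, an assignment correlated with the planted one can be used to invert a random local function when there are enough constraints \cite{BQ}, and distinguishers can be turned into inverters using polynomially more constraints \cite{App}. Success probabilities can be amplified for planted clique \cite{HS}. To our knowledge, no earlier result determines the possible values of the polynomial-time limit of the SBM in a regime where a gap is expected.

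\section{Results}
\subsection{Definitions and terminologies}
Fix $k$, a probability vector $p\in(0,1)^k$ and a nonzero symmetric matrix $Q\in[0,\infty)^{k\times k}$. In $\SBM(n,p,Q/n)$, the labels $\sigma_v$, $v\in[n]$, are i.i.d.\ with law $p$. Given the labels, each pair $uv$ is an edge of $G$ independently with probability $Q_{\sigma_u\sigma_v}/n$. Put $d_i=(Qp)_i$. An algorithm is a randomized Turing machine, which may be tailored to $(k,p,Q)$. ``With high probability'' (w.h.p.) means with probability $1-o(1)$.

\begin{definition}
A labelling has \emph{accuracy} $\alpha$ if it agrees with $\sigma$ on at least $\alpha n$ vertices after a permutation of the labels. A matrix $F$ has \emph{error} $n^{-2}\sum_{u,v}(F_{uv}-Q_{\sigma_u\sigma_v})^2$.

Let $\delta^*$ be the infimum of the $\delta$ such that some polynomial-time algorithm w.h.p.\ outputs a matrix of error at most $\delta$. Let $\alpha^*$ be the supremum of the $\alpha$ such that some polynomial-time algorithm w.h.p.\ outputs a list containing a labelling of accuracy $\alpha$.
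\end{definition}
Allowing a list is equivalent to revealing the labels of $O(\log n)$ random vertices. No list or side information enters the definition of $\delta^*$.

Let $\Delta$ be the simplex of probability vectors on $[k]$, with vertices $e_1,\dots,e_k$ and the Euclidean norm. A \emph{channel} is a probability measure on $\Delta$. Channels form a compact space under the Wasserstein-1 distance $W$. Set
\[
\acc(\nu)=\int\max_i x(i)\,d\nu,\qquad \Phi(\nu)=\int\|x\|^2d\nu,\qquad
\mse(\nu)=\sum_{i,j}p_ip_jQ_{ij}^2-\iint (x^TQx')^2\,d\nu\,d\nu .
\]
These functions are Lipschitz for $W$.

\begin{definition}
For a partition $Z$ of the vertices, let $x_v[Z]\in\Delta$ be the distribution of the true labels in the class of $v$. The \emph{channel of $Z$}, denoted $\nu[Z]$, is the empirical distribution of the vectors $x_v[Z]$.
\end{definition}
Thus $\acc(\nu[Z])$ is the fraction of vertices labelled correctly when each class receives its majority label. Up to $o(1)$, $\mse(\nu[Z])$ is the error of the best matrix that is constant on pairs of classes. If $Z'$ refines $Z$, then $\nu[Z]\preceq\nu[Z']$ in the convex order. Hence refining does not decrease $\acc$ or $\Phi$, and does not increase $\mse$.

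\begin{definition}
For $m\ge0$ and $x_1,\dots,x_m\in\Delta$, define
\[
w(x_1,\dots,x_m)(i)=\frac{p_ie^{-d_i}}{m!}\prod_{l=1}^m(Qx_l)(i),\qquad |w|=\sum_iw(i),\qquad \mathrm{bp}(x_1,\dots,x_m)=\frac w{|w|},
\]
with $\mathrm{bp}=p$ if $|w|=0$. The measure $\BP(\nu)$ is given by
\[
\int\psi\,d\BP(\nu)=\sum_{m\ge0}\int |w|\,\psi(w/|w|)\,d\nu^{\otimes m}.
\]
A \emph{fixed point} is a channel $\nu$ of mean $p$ with $\BP(\nu)=\nu$. The set of fixed points is $\F$.
\end{definition}
This is the usual density evolution: if each neighbor of a vertex is observed through $\nu$, then the posterior of the vertex has law $\BP(\nu)$. The map is continuous in $(\nu,Q)$, so $\F$ is compact.

\subsection{Partial recovery}
\begin{theorem}\label{t1}
For every $(k,p,Q)$, there are $\nu,\nu'\in\F$ such that $\alpha^*=\acc(\nu)$ and $\delta^*=\mse(\nu')$.
\end{theorem}
If the recursion has three solutions, for example, then the polynomial-time limit is one of three numbers that are defined without reference to computation. Moreover, $\alpha^*$ is nondecreasing when $Q$ is scaled up, since edges can be deleted. So it cannot follow a branch of solutions whose accuracy decreases with the density.

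\subsection{Recovery without the parameters}
\begin{theorem}\label{t2}
For each integer $c\ge3$, {\tt Agnostic-partition}$(G,c)$ (see Section \ref{algo}) runs in time $O(n^{c+2})$. It outputs a partition $U$ with $O(\log\log n)$ classes and a matrix $\hat Q$. For every $(k,p,Q)$ and $\e>0$ the following hold.
\begin{itemize}
\item[(a)] If some algorithm running in time $O(n^c)$ has accuracy $\alpha$ w.h.p., then w.h.p.
\[\acc(\nu[U])\ge\min\{\acc(\nu):\nu\in\F,\ \acc(\nu)\ge\alpha\}-\e.\]
\item[(b)] If some algorithm running in time $O(n^c)$ has error at most $\delta$ w.h.p., then w.h.p.\ the error of $\hat Q$ is at most
\[\max\{\mse(\nu):\nu\in\F,\ \mse(\nu)\le\delta\}+\e.\]
\end{itemize}
In both cases the set of fixed points in question is nonempty.
\end{theorem}
The algorithm is a universal search and is not practical. The content of the theorem is the improvement to a fixed point.

\subsection{All-or-nothing below the Kesten--Stigum threshold}
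The symmetric model with parameters $(k,d,\lambda)$ has $p_i=1/k$ and $Q_{ij}=d(1-\lambda+\lambda k\mathbf 1_{i=j})$. Its average degree is $d$, and the KS threshold is $d\lambda^2=1$.

\begin{theorem}\label{t3}
For every $\gamma\in(0,1)$ there is $k_0$, and for every $k\ge k_0$ there is $d_0$, such that the following holds when $d\ge d_0$ and $d\lambda^2\le1-\gamma$. Suppose that for some $\e,C>0$, a polynomial-time algorithm has accuracy $1/k+\e$ in the model $(k,d,\lambda)$ with probability at least $n^{-C}$, for infinitely many $n$. Then a polynomial-time algorithm has accuracy $1-\gamma$ in the model $(k,d,(1+\gamma)\lambda)$ w.h.p., along an infinite sequence of sizes.
\end{theorem}
Both algorithms see only the graph and output a single labelling. The advantage $\e$ may be arbitrarily small in terms of $k$ and $d$, and BP started from such a weak estimate loses it. In this range of $k$ and $d$, the conjectured hardness of weak recovery below the KS threshold therefore follows from the hardness of labelling $99\%$ of the vertices below that threshold.

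\section{Proof Techniques and Algorithms}
\subsection{Running belief propagation backwards}
One half of the fixed-point equation is familiar \cite{MNS16}. To estimate the label of $v$, delete its edges, estimate the labels of its neighbors, and apply BP. So the best efficient channel should be at least as good as its image under BP.

For the other half, note that a vertex is visible only through its neighbors. Suppose that an algorithm estimates $\sigma_v$ better than BP does from the best estimates of the neighbors. To learn about a vertex $u$, attach an isolated vertex to $u$ and to a few random vertices whose labels we guess. The modified graph is, up to a bounded change of measure, a sample of the model, and the algorithm's answer at the attached vertex carries information on $\sigma_u$. This improves the best estimate, which is a contradiction.

To make this rigorous, we take a partition that no efficient refinement improves much. This is the energy-increment argument behind complexity-theoretic regularity and multicalibration \cite{TTV,HKRR}. Since the refinements may use a few revealed labels, efficient tests cannot distinguish the labels of random vertices from independent draws from their estimates. This is a computational version of the pinning lemma \cite{Mon,CKPZ}, and the cavity computation then goes through.

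\subsection{The {\tt Agnostic-partition} algorithm}\label{algo}
The algorithm enumerates programs in the manner of Levin \cite{Lev}. Programs are defined in Section \ref{core}. Each assigns a symbol from a finite alphabet to a given vertex, in time $O(n^c)$.

\medskip\noindent{\bf The {\tt Agnostic-partition} algorithm.} The inputs are $(G,c)$.

(1) Remove $h=\lfloor\log^2n\rfloor$ random edges, and orient them at random. Call the remaining graph $G^-$.

(2) Let $J=\log^*n$. Run the first $J$ label-free programs at every vertex of $G^-$. Two vertices are in the same class of $U$ if all of their outputs agree.

(3) Let $\pi_z$ be the fraction of vertices in class $z$, and $h_{zz'}$ the number of removed edges going from $z$ to $z'$. For $u\in z$ and $v\in z'$, set $\hat Q_{uv}=\frac{2|E(G)|}{n}\cdot\frac{h_{zz'}}{h\pi_z\pi_{z'}}$.

\subsection{Amplification}
The fixed point found on a given graph could be random, and could single out some of the communities. For Theorem \ref{t3}, we rerandomize the graph many times, at a small cost in signal. Reverse hypercontractivity shows that every outcome of inverse-polynomial probability then appears. The best channel is consequently a symmetric fixed point, for all but countably many $\lambda$, and its quality is nondecreasing in $|\lambda|$. For many communities, the nontrivial fixed points that are not nearly perfect get worse as $|\lambda|$ grows, so they are excluded.

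\section{Open problems}
Theorem \ref{t3} should hold at all degrees and without the factor $1+\gamma$. It would also be interesting to know whether $\nu$ and $\nu'$ in Theorem \ref{t1} can always be taken equal, and to treat diverging degrees with a bounded signal-to-noise ratio, where attaching a vertex would require guessing too many labels.

\begin{thebibliography}{99}\small
\bibitem{AS15} E. Abbe, C. Sandon, \emph{Recovering communities in the general stochastic block model without knowing the parameters}, arXiv:1506.03729.
\bibitem{AS18} E. Abbe, C. Sandon, \emph{Proof of the achievability conjectures for the general stochastic block model}, Comm. Pure Appl. Math. (2018).
\bibitem{App} B. Applebaum, \emph{Pseudorandom generators with long stretch and low locality from random local one-way functions}, SIAM J. Comput. (2013).
\bibitem{BMNN} J. Banks, C. Moore, J. Neeman, P. Netrapalli, \emph{Information-theoretic thresholds for community detection in sparse networks}, COLT 2016.
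\bibitem{BQ} A. Bogdanov, Y. Qiao, \emph{On the security of Goldreich's one-way function}, Comput. Complexity (2012).
\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborov\'a, \emph{Information-theoretic thresholds from the cavity method}, Adv. Math. (2018).
\bibitem{DKMZ} A. Decelle, F. Krzakala, C. Moore, L. Zdeborov\'a, \emph{Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications}, Phys. Rev. E (2011).
\bibitem{DHSS} J. Ding, Y. Hua, L. Slot, D. Steurer, \emph{Low degree conjecture implies sharp computational thresholds in stochastic block model}, 2025.
\bibitem{DM} T. Dominguez, J.-C. Mourrat, \emph{Critical point representation of the mutual information in the sparse stochastic block model}, arXiv:2406.15233.
\bibitem{FJSW} D. Fu, C. Jones, Y. Sohn, A. Wein, \emph{Degree-$o(n)$ optimality of approximate message passing}, arXiv:2611.35830.
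\bibitem{HKRR} \'U. H\'ebert-Johnson, M. Kim, O. Reingold, G. Rothblum, \emph{Multicalibration: calibration for the (computationally-identifiable) masses}, ICML 2018.
\bibitem{HS} S. Hirahara, N. Shimizu, \emph{Hardness self-amplification: simplified, optimized, and unified}, STOC 2023.
\bibitem{Lev} L. Levin, \emph{Universal sequential search problems}, Probl. Inf. Transm. (1973).
\bibitem{Li} Z. Li, \emph{Algorithmic contiguity from low-degree heuristic II: predicting detection-recovery gaps}, arXiv:2604.17410.
\bibitem{Mas} L. Massouli\'e, \emph{Community detection thresholds and the weak Ramanujan property}, STOC 2014.
\bibitem{Mon} A. Montanari, \emph{Estimating random variables from random sparse observations}, Eur. Trans. Telecommun. (2008).
\bibitem{MW} A. Montanari, A. Wein, \emph{Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation}, arXiv:2212.06996.
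\bibitem{MNS15} E. Mossel, J. Neeman, A. Sly, \emph{Reconstruction and estimation in the planted partition model}, Probab. Theory Related Fields (2015).
\bibitem{MNS16} E. Mossel, J. Neeman, A. Sly, \emph{Belief propagation, robust reconstruction and optimal recovery of block models}, Ann. Appl. Probab. (2016).
\bibitem{MNS18} E. Mossel, J. Neeman, A. Sly, \emph{A proof of the block model threshold conjecture}, Combinatorica (2018).
\bibitem{MOS} E. Mossel, K. Oleszkiewicz, A. Sen, \emph{On reverse hypercontractivity}, Geom. Funct. Anal. (2013).
\bibitem{OAI} OpenAI, \emph{The exact reconstruction threshold for the three-state symmetric channel}, preprint, 2026.
\bibitem{PP} M. Payar\'o, D. Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inf. Theory (2009).
\bibitem{Pis} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206 (1986).
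\bibitem{Sly} A. Sly, \emph{Reconstruction for the Potts model}, Ann. Probab. (2011).
\bibitem{SW} Y. Sohn, A. Wein, \emph{Sharp phase transitions in estimation with low-degree polynomials}, arXiv:2502.14407.
\bibitem{TTV} L. Trevisan, M. Tulsiani, S. Vadhan, \emph{Regularity, boosting, and efficiently simulating every high-entropy distribution}, CCC 2009.
\bibitem{YP} Q. Yu, Y. Polyanskiy, \emph{Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations}, IEEE Trans. Inf. Theory (2024).
\end{thebibliography}

\section{Appendix}
\subsection{The fixed-point property}\label{core}
\subsubsection{Formal results}
Alongside $(\sigma,G)$, draw i.i.d.\ uniform vertices $s_1,s_2,\dots$, called \emph{probes}, and a sequence of independent random tapes. Fix integers $c\ge3$ and $K\ge0$.

\begin{definition}
A \emph{program} is a deterministic machine together with a constant $C$. It reads a graph on $[n]$, a tuple of vertices of fixed length, the first $C$ tapes, and the first $\lfloor K\log n\rfloor+C$ probes with their true labels. It is stopped after $Cn^c$ steps, and its output is in $[C]$. It is \emph{label-free} if it does not read the labels of the probes.

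A \emph{test} on $m$ vertices is an array $F_u\in[-1,1]^{[k]^m}$, for $u=(u_1,\dots,u_m)$, that is a fixed function of the output of a program on $(G,u)$. We view $F_u$ as a multilinear form on $\Delta^m$, and write $\sigma_u$ for $(e_{\sigma_{u_1}},\dots,e_{\sigma_{u_m}})$.
\end{definition}
A program $Z$ on single vertices defines a partition of $[n]$, also written $Z$. There are countably many programs, and we enumerate them so that the $j$-th has constant at most $j$.

A program may call other programs a bounded number of times, on $G$ or on $G$ with the edges at one vertex changed, passing on the same probes, labels and tapes. It may also use boundedly many \emph{fresh} probes and tapes, meaning ones that those programs do not read. The function that defines a test is arbitrary, so it may involve $p$ and $Q$. We ignore the exponentially small error made in sampling a uniform element of a set from random bits.

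\begin{proposition}\label{main}
Every infinite set of sizes has an infinite subset $\N$ with the following property. For every program $A$ and $\e>0$, there is a program $Z$ refining $A$ such that
\begin{itemize}
\item[(i)] $\limsup_{n\in\N}\E\,W(\nu[Z],\F)\le\e$;
\item[(ii)] for every test $F$ on two vertices,
\[\limsup_{n\in\N}\E\Big|\avg_{u,v}\big(F_{uv}(e_{\sigma_u},e_{\sigma_v})-F_{uv}(x_u[Z],x_v[Z])\big)\Big|\le\e.\]
\end{itemize}
\end{proposition}

\subsubsection{Proof of Proposition \ref{main}}
By a diagonal argument, choose $\N$ so that $\varphi(Z)=\lim_{n\in\N}\E\,\Phi(\nu[Z])$ exists for every program $Z$ on single vertices. Given $\eta\in(0,1)$, choose $Z$ with $\varphi(Z)\ge\sup\varphi-\eta^2$. Replacing $Z$ by the pair $(Z,A)$, we may assume that it refines $A$. All limits below are along $\N$. The constants in $O(\cdot)$ depend only on $p$, $Q$ and the indicated subscripts. In particular, they do not depend on $Z$ or on the test.

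Take $L$ fresh probes, and let $x_v=x_v(G)$ be the empirical distribution of the labels of those that lie in the class of $v$ (or $e_1$ if there are none). If that class contains a fraction $\pi$ of the vertices, the mean squared distance to $x_v[Z]$ is at most $\E[2/(1+\mathrm{Bin}(L,\pi))]\le2/(L\pi)$. So, for a large constant $L$,
\begin{equation}\label{cal}
\E\avg_v\|x_v-x_v[Z]\|^2\le\eta^2 .
\end{equation}
The vector $x_v$ takes finitely many values and is computed by a program. Let $\hat\nu(G)$ be the empirical distribution of the $x_v(G)$.

\begin{lemma}\label{indep}
For every test $F$ on $m$ vertices,
\[
\E\Big|\avg_u\big(F_u(\sigma_u)-F_u(x_{u_1},\dots,x_{u_m})\big)\Big|\le 2m\sqrt k\,\eta+o(1).
\]
\end{lemma}
\begin{proof}
Let $m=1$, and let $Z'$ be the common refinement of $Z$ and the program behind $F$. Since $F$ is constant on the classes of $Z'$, we have $\avg_v F_v(e_{\sigma_v})=\avg_v F_v(x_v[Z'])$. Since $x_v[Z]$ is the mean of $x_\cdot[Z']$ over the $Z$-class of $v$,
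\[
\E\avg_v\|x_v[Z']-x_v[Z]\|^2=\E\,\Phi(\nu[Z'])-\E\,\Phi(\nu[Z])\le\eta^2+o(1).
\]
The claim follows from \eqref{cal} and the Cauchy--Schwarz inequality.

For general $m$, the difference is the sum over $l\le m$ of
\[
F_u(e_{\sigma_{u_1}},\dots,e_{\sigma_{u_{l-1}}},\;e_{\sigma_{u_l}}-x_{u_l},\;x_{u_{l+1}},\dots,x_{u_m}).
\]
In the $l$-th term, move the average over the $u_j$ with $j\ne l$ outside the absolute value, and take these vertices to be fresh probes. Their labels are then available to a program. The term becomes $F'_{u_l}(e_{\sigma_{u_l}}-x_{u_l})$ for a test $F'$ on one vertex, and the first case applies.
\end{proof}
Together with \eqref{cal}, this proves (ii) for small $\eta$.

To prove (i), let $v$ be a uniform vertex and let $u_1,\dots,u_m$ be its neighbors in random order. Let $G^v$ be $G$ with the edges at $v$ deleted.

\begin{lemma}\label{cav}
Up to total variation $o(1)$, the tuple $(\sigma,G^v,v,u_1,\dots,u_m)$ can be generated as follows. Draw $(\sigma^\circ,G^\circ)\sim\SBM(n,p,Q/n)$ and a uniform isolated vertex $v$ of $G^\circ$. Put $G^v=G^\circ$, and $\sigma=\sigma^\circ$ outside $v$. Choose $\sigma_v=i$ and the tuple $u=(u_1,\dots,u_m)$ with probability proportional to $n^{-m}w(\sigma^\circ_u)(i)$. The normalizing constant tends to $1$ in probability.
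\end{lemma}
\begin{proof}
Consider $v$, the labels outside $v$, and the graph $G-v$. Their likelihood under the procedure, relative to their true law, is
\[
\frac{n\sum_ip_i\prod_{t\ne v}(1-Q_{i\sigma_t}/n)}{1+\#\{\text{isolated vertices of }G-v\}}.
\]
The numerator and the denominator are both $(1+o(1))\,n\sum_ip_ie^{-d_i}$ in probability. So the two laws are $o(1)$-close.

Under the true law and given these data, $\sigma_v$ has law $p$, and each $t$ is a neighbor of $v$ independently with probability $Q_{\sigma_v\sigma_t}/n$. The label frequencies converge to $p$, so Poisson approximation gives the stated weights.
\end{proof}
The finitely many programs used below read $O(\log n)$ probes. W.h.p.\ none of these is $v$, so they have the same labels under $\sigma$ and $\sigma^\circ$.

Fix $M$ and put $\tau_M=\sum_{m>M}(\max Q)^m/m!$, so that $\pp(m>M)\le\tau_M$. Define
\[
y_v=\mathrm{bp}\big(x_{u_1}(G^v),\dots,x_{u_m}(G^v)\big)\quad\text{if }m\le M,\qquad y_v=p\quad\text{otherwise}.
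\]
This is a test on one vertex.

\begin{lemma}\label{rec}
$\E\|x_v-y_v\|^2\le2\tau_M+O_M(\eta)+o(1)$.
\end{lemma}
\begin{proof}
Let $F_v=x_v-y_v$, which is a test. By Lemma \ref{cav},
\[
\E\big[\mathbf 1_{m\le M}\langle F_v,e_{\sigma_v}-y_v\rangle\big]
=\sum_{m\le M}\E\avg_u\sum_iw(\sigma^\circ_u)(i)\big(F_v(i)-\langle F_v,y_v\rangle\big)+o(1).
\]
On the right, $F_v$ and $y_v$ are evaluated on the graph obtained from $G^\circ$ by joining $v$ to $u_1,\dots,u_m$. A program with input $(G^\circ,u)$ can choose $v$ with a fresh tape and build this graph. The sum over $i$ is multilinear in $\sigma^\circ_u$, so it is a test on $m$ vertices for the sample $(\sigma^\circ,G^\circ)$, up to a bounded factor.

Lemma \ref{indep} therefore lets us replace $w(\sigma^\circ_u)$ by $w(x_{u_1}(G^\circ),\dots,x_{u_m}(G^\circ))$, at a cost $O_M(\eta)+o(1)$. Except for a fraction $o(1)$ of the tuples $u$, the latter vector is proportional to $y_v$, and then the sum over $i$ vanishes. Thus
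\[|\E\langle F_v,e_{\sigma_v}-y_v\rangle|\le2\tau_M+O_M(\eta)+o(1).\]
Lemma \ref{indep} also gives $|\E\langle F_v,e_{\sigma_v}-x_v\rangle|\le O(\eta)+o(1)$. The difference of the two inner products is $\|x_v-y_v\|^2$.
\end{proof}

\begin{lemma}\label{stab}
$\E\,W(\hat\nu(G),\hat\nu(G^v))\le O(\sqrt\eta)+o(1)$.
\end{lemma}
\begin{proof}
Let $t$ be an independent uniform vertex, and put $x'_t=x_t(G^v)$. By Lemma \ref{cav},
\[\E\|e_{\sigma_t}-x'_t\|^2=\E\|e_{\sigma_t}-x_t\|^2+o(1).\]
Expanding the left side around $x_t$ gives
\[\E\|x_t-x'_t\|^2=-2\E\langle x_t-x'_t,e_{\sigma_t}-x_t\rangle+o(1).\]
If $v$ is taken to be a fresh probe, then $x_t-x'_t$ is a test. By Lemma \ref{indep}, the right side is $O(\eta)+o(1)$.
\end{proof}

We can now conclude. Fix a Lipschitz function $\psi$ on $\Delta$ with $|\psi|\le1$, and put
\[B(\nu)=\int\psi\,d\BP(\nu),\qquad D(\nu)=\int\psi\,d\nu-B(\nu).\]
Both are bounded and uniformly continuous. Write $a\approx b$ if $\limsup_n|a-b|$ tends to zero when $\eta\to0$ and then $M\to\infty$. Put $\hat\nu^\circ=\hat\nu(G^v)$. Lemmas \ref{rec} and \ref{stab} give
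\[
\E\,D(\hat\nu)^2=\E\big[D(\hat\nu)\big(\psi(x_v)-B(\hat\nu)\big)\big]\approx\E\big[D(\hat\nu^\circ)\big(\psi(y_v)-B(\hat\nu^\circ)\big)\big].
\]
Write $x_u=(x_{u_1}(G^\circ),\dots,x_{u_m}(G^\circ))$. By Lemma \ref{cav}, and then Lemma \ref{indep},
\begin{align*}
\E\big[D(\hat\nu^\circ)\psi(y_v)\big]
&\approx\sum_{m\le M}\E\Big[D(\hat\nu^\circ)\avg_u|w(\sigma^\circ_u)|\,\psi(\mathrm{bp}(x_u))\Big]\\
&\approx\sum_{m\le M}\E\Big[D(\hat\nu^\circ)\avg_u|w(x_u)|\,\psi(\mathrm{bp}(x_u))\Big]
\approx\E\big[D(\hat\nu^\circ)B(\hat\nu^\circ)\big].
\end{align*}
The bounded factor $D(\hat\nu^\circ)$ causes no difficulty, because the absolute value in Lemma \ref{indep} is inside the expectation. Hence $\E\,D(\hat\nu)^2\approx0$, and by \eqref{cal} the same holds with $\nu[Z]$ in place of $\hat\nu$.

The mean of $\nu[Z]$ tends to $p$ in probability. By compactness, for each $\e>0$ there are finitely many functions $\psi$ and a tolerance with this property: a channel whose mean is within the tolerance of $p$, and whose values $|D(\nu)|$ are all below the tolerance, lies within $\e$ of $\F$. This proves (i) for small $\eta$. \qed

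\subsection{Proofs of Theorems \ref{t1} and \ref{t2}}
\begin{lemma}\label{hold}
Remove $h=\lfloor\log^2n\rfloor$ random edges from $G$, and order and orient them at random. The joint law of $\sigma$, the remaining graph and these edges is $o(1)$-close in total variation to the following: a sample $(\sigma,G)$ of the model, and $h$ conditionally independent ordered pairs $(u,v)$, drawn with probability proportional to $Q_{\sigma_u\sigma_v}$.
\end{lemma}
\begin{proof}
Let $S=\sum_{u,v}Q_{\sigma_u\sigma_v}$, which is $\Theta(n^2)$ w.h.p. Under the second law, the pairs are w.h.p.\ distinct non-edges with distinct endpoints. On this event the likelihood ratio is
\[(1+O(h/n))\prod_{l\le h}\frac{S/(2n)}{|E(G)|+l}.\]
It tends to $1$, because $|E(G)|=S/(2n)+O(n^{0.6})$ w.h.p.
\end{proof}

Let $U_K$ be the common refinement of the first $J=\log^*n$ programs on single vertices. It has at most $J^J=O(\log\log n)$ classes, and it refines any fixed program once $n$ is large.

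\begin{lemma}\label{round}
Suppose that a program $A$ has $\acc(\nu[A])\ge\alpha$ w.h.p. Then $\alpha^+=\min\{\acc(\nu):\nu\in\F,\ \acc(\nu)\ge\alpha\}$ exists, and $\acc(\nu[U_K])\ge\alpha^+-\e$ w.h.p.\ for every $\e>0$.
\end{lemma}
\begin{proof}
Proposition \ref{main}(i) gives fixed points with accuracy at least $\alpha-\e'$ for every $\e'>0$. By compactness, $\alpha^+$ exists. Again by compactness, we can choose $\e'\le\e/2$ so that every fixed point with accuracy at least $\alpha-\e'$ has accuracy at least $\alpha^+-\e/2$.

Suppose that the conclusion fails with probability at least $\e_0>0$ on an infinite set of sizes. Along an infinite subset, Proposition \ref{main} gives a program $Z$ refining $A$ with $W(\nu[Z],\F)\le\e'$ with probability at least $1-\e_0/2$. When this holds and $A$ succeeds, the nearest fixed point has accuracy at least $\alpha-\e'$. Then $\acc(\nu[U_K])\ge\acc(\nu[Z])\ge\alpha^+-\e$, a contradiction.
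\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $K=0$. A program then reads a bounded number of labels, so it is refined by the label-free program that tries all their values. Hence $U$ also refines any fixed program for large $n$. By Lemma \ref{hold}, we may treat $G^-$ as a sample of the model. The proof of Lemma \ref{round} now gives (a). Step (2) takes time $n^{c+1+o(1)}$.

For (b), condition on $\sigma$ and $U$. By Lemma \ref{hold}, the counts $h_{zz'}$ may be treated as multinomial. So the mean squared distance from $\hat Q$ to the block averages of $(Q_{\sigma_u\sigma_v})$ is $O(J^{2J}/h)+o(1)=o(1)$ in probability. Thus $\hat Q$ has error $\mse(\nu[U])+o(1)$.

Let $F$ be the output of the given algorithm. Clip its entries to a bounded interval containing those of $Q$, and round them to a grid of mesh $\e'$. This increases the error by at most $O(\e')$, and makes $F_{uv}Q$ a bounded multiple of a test on two vertices.

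Suppose that (b) fails with probability at least $\e_0$ on an infinite set of sizes. Along a subset, Proposition \ref{main} gives $Z$ such that, with probability at least $1-\e_0/2$, we have $W(\nu[Z],\F)\le\e'$ and
\begin{align*}
\avg_{u,v}(F_{uv}-Q_{\sigma_u\sigma_v})^2
&\ge\avg_{u,v}\big(F_{uv}^2-2F_{uv}\,x_u[Z]^TQx_v[Z]+Q_{\sigma_u\sigma_v}^2\big)-\e'\\
&\ge\mse(\nu[Z])-\e'-o(1).
\end{align*}
So, when the algorithm succeeds, $\nu[Z]$ is within $\e'$ of a fixed point whose $\mse$ is at most $\delta+O(\e')$. The same argument along any infinite set of sizes shows, by compactness, that the maximum in (b) exists. For small $\e'$, compactness also shows that $\mse(\nu[Z])$ is at most this maximum plus $\e/2$. Since $\mse(\nu[U])\le\mse(\nu[Z])$, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
For $\delta>\delta^*$, Theorem \ref{t2}(b) gives a fixed point with $\mse$ in $[\delta^*,\delta]$. Let $\delta\downarrow\delta^*$ and use compactness.

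Next, let $\alpha<\alpha^*$ and $\e>0$. Take a list algorithm that achieves $\alpha$, and close its list under permutations of the labels. Select the member that agrees best with the labels of $\lfloor K\log n\rfloor$ probes. For large $K$, Hoeffding's inequality and a union bound show that this is a program $A$ with $\acc(\nu[A])\ge\alpha-\e$ w.h.p.

Now try all values for the labels of the first $\lfloor K\log n\rfloor+J$ probes. For each, compute $U_K$ and list every labelling that is constant on its classes. This takes polynomial time. By Lemma \ref{round}, the list achieves accuracy $(\alpha-\e)^+-\e$, which is therefore at most $\alpha^*$. So some fixed point has accuracy in $[\alpha-\e,\alpha^*+\e]$. Let $\alpha\uparrow\alpha^*$ and $\e\downarrow0$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
\subsubsection{Amplifying the success probability}
We use reverse hypercontractivity \cite{MOS} in the following form. On a finite product probability space, let $T$ resample each coordinate independently with probability $\kappa\in(0,1)$. Then $\|Tf\|_b\ge\|f\|_a$ for $f\ge0$ whenever $b<a<1$ and $(1-b)/(1-a)\le1/(1-\kappa)$. Taking $a=-b=\kappa/2$ and $0\le f\le1$ gives
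\begin{equation}\label{rh}
\E\big[(Tf)^{-\kappa/2}\big]\le1/\E f .
\end{equation}

\begin{lemma}\label{amp}
Let $Q=\theta Q'+\beta\mathbf 1\mathbf 1^T$, with $Q'$ nonnegative, $\theta\in(0,1)$ and $\beta>0$. Let $\zeta>0$ be rational with $(1+\zeta)\theta<1$, and put $N=\lceil(1+\zeta)n\rceil$. Let $A$ be a polynomial-time algorithm that outputs a partition, and let $C>0$.

There is a polynomial-time algorithm that takes $G'\sim\SBM(N,p,Q'/N)$ and outputs a list of partitions of $n$-element subsets of $[N]$, with the following property. If $\pp(\nu[A]\in\mathcal U_n)\ge n^{-C}$ under $\SBM(n,p,Q/n)$, then w.h.p.\ some member has its channel, computed on its subset, in $\mathcal U_n$.
\end{lemma}
\begin{proof}
One trial does the following. Choose a uniform $n$-subset $S$ and order it at random. Inside $S$, keep each edge with probability $\theta N/n+\beta/n$, and add each non-edge with probability $\beta/n$. Given the labels, the resulting graph $G$ has independent edges with probabilities exactly $Q_{\sigma_u\sigma_v}/n$. Run $A$ on $G$, and call the trial a success if the channel lies in $\mathcal U_n$.

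The success probability given the labels on $S$ depends only on their counts. It is at least $n^{-C}/2$ on a set of count vectors of probability at least $n^{-C}/2$. By Hoeffding's inequality, this set contains a vector $n^*$ within $O(\sqrt{n\log n})$ of $np$.

W.h.p.\ the counts $N^*$ of $\sigma$ are within $\sqrt{N\log N}$ of $Np$. For such $\sigma$, the probability that $S$ has counts $n^*$ is at least
\[
\pp\big(\mathrm{Mult}(n,p)=n^*\big)\,\pp\big(\mathrm{Mult}(N-n,p)=N^*-n^*\big)\ge n^{-O(1)}.
\]
Here we used that a type $q$ has probability at least $(n+1)^{-k}e^{-nD(q\|p)}$ among $n$ samples.

Fix $\sigma$ and a set $S$ with counts $n^*$. Let $f(G)$ be the success probability over the ordering and the coins of $A$, so that $\E f\ge n^{-C}/2$. Whatever $G'$ is, each pair is an edge of $G$ with probability at least $\beta/n$, and a non-edge with probability bounded below. So, for a constant $\kappa>0$, its conditional law is at least $\kappa$ times its marginal law.

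We can therefore generate $G$ from $G'$ in two steps. First produce a graph $G''$, pair by pair, with the same marginal law as $G$. Then resample each pair with probability $\kappa$. The success probability given $G'$ is $\E[Tf(G'')\mid G']$. By Jensen's inequality, \eqref{rh} and Markov's inequality, it is at least $n^{-2(C+1)/\kappa}$, except with probability $2/n$.

Averaging over $S$, we find that with probability at least $1-4/n$ over $G'$, this bound holds for half of the sets with counts $n^*$. So w.h.p.\ a trial succeeds with probability $n^{-O(1)}$ given $(\sigma,G')$, and polynomially many trials contain a success. The two edge probabilities are needed only to $O(\log n)$ binary digits, and we try all values.
\end{proof}

\subsubsection{The best channel is a symmetric fixed point}
For $s\in[0,\gamma]$, let $Q_s$ be the matrix of the symmetric model $(k,d,(1+s)\lambda)$, and let $\F_s$ be its set of fixed points. For large $d$, all these matrices are positive. If $s<s'$, then
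\[Q_s=\theta Q_{s'}+(1-\theta)d\,\mathbf 1\mathbf 1^T,\qquad \theta=\frac{1+s}{1+s'},\]
so Lemma \ref{amp} applies.

Call a channel $\nu$ \emph{reachable} at $s$ if, for every $\eta>0$, some polynomial-time algorithm $A$ that outputs a partition with a bounded number of classes satisfies $\pp(W(\nu[A],\nu)\le\eta)\ge n^{-O(1)}$ for infinitely many $n$. Programs may be used in place of algorithms here, since the labels of their probes can be guessed with probability $n^{-O(1)}$.

The reachable channels form a nonempty compact set. Let $\Phi_s$ be the maximum of $\Phi$ on it. By compactness, the hypothesis of Theorem \ref{t3} gives a channel reachable at $0$ with accuracy at least $1/k+\e$. Hence $\Phi_0>1/k$.

\begin{lemma}\label{sym}
The function $s\mapsto\Phi_s$ is nondecreasing. If it is right-continuous at $s<\gamma$, then every reachable $\nu$ with $\Phi(\nu)=\Phi_s$ is in $\F_s$ and is invariant under permutations of the labels.
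\end{lemma}
\begin{proof}
Let $\nu$ be reachable at $s$, and let $s'>s$. We first find $\nu'\in\F_{s'}$, reachable at $s'$, with $\nu'\succeq\tau\nu$ for every permutation $\tau$ of $[k]$.

Fix $\eta>0$. By the symmetry of the model, an algorithm that reaches $\nu$ within $\eta$ also reaches each $\tau\nu$ within $\eta$, with the same probability. Apply Lemma \ref{amp} with $\zeta\le\eta$, and extend each partition to $[N]$ by one extra class. Along an infinite set of sizes, the list w.h.p.\ contains, for every $\tau$, a partition whose channel is within $O(\eta)$ of $\tau\nu$.

With $O(\log N)$ probes, estimate the joint distribution of label and class for all members of the list, to within $\eta$ in $\ell_1$. Round the estimates to a finite $\eta$-net, and keep one member for each net point that occurs. Joint distributions at $\ell_1$-distance $O(\eta)$ have channels at distance $O(\eta)$. So the common refinement of the kept members is a program $A'$, for some $c$ and $K$, that w.h.p.\ refines a partition with channel within $O(\eta)$ of each $\tau\nu$.

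Proposition \ref{main} refines $A'$ to a program $Z$ with $W(\nu[Z],\F_{s'})\le\eta$ with probability at least $1/2$, along an infinite set of sizes. Cover the channels by finitely many balls of radius $\eta$. For one of the balls and infinitely many sizes, $\nu[Z]$ lies in the ball and has all the above properties, with probability bounded below. Let $\nu'$ be a limit point of the centers of these balls as $\eta\to0$. The convex order is closed under limits, so $\nu'$ is as required. In particular, $\Phi_{s'}\ge\Phi_s$.

Now suppose that $\Phi(\nu)=\Phi_s$. A martingale coupling of $\tau\nu$ and $\nu'$ gives
\[W(\tau\nu,\nu')^2\le\Phi(\nu')-\Phi(\nu)\le\Phi_{s'}-\Phi_s.\]
Let $s'\downarrow s$. Then $\nu'$ converges to $\tau\nu$ for every $\tau$, so $\nu$ is invariant. It belongs to $\F_s$ by the continuity of $\BP$.
\end{proof}

\subsubsection{Symmetric fixed points for many communities}
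For a permutation-invariant channel $\nu$, put $X(\nu)=k\Phi(\nu)-1$ and $\xi_i=kx(i)-1$. Then
\[\textstyle\int\xi_i\,d\nu=0,\qquad\int\xi_i^2\,d\nu=X,\qquad\int\xi_i\xi_j\,d\nu=-X/(k-1)\quad(i\neq j).\]
Consider the model $(k,d,\lambda)$ and write $\rho=d\lambda^2$. Take a Poisson process on $\Delta$ with intensity $d\cdot\nu$. Let $L_i$ be the product of $1+\lambda\xi_i$ over its points, and let $\bar L=\frac1k\sum_iL_i$. Then $\BP(\nu)$ is the law of $(L_i/k\bar L)_i$ under the measure $\bar L\,d\pp$. Also,
\[\textstyle\E L_i=1,\qquad\E L_iL_j=\exp\big(\rho\int\xi_i\xi_j\,d\nu\big).\]

\begin{lemma}\label{gap}
If $\rho\le1-\gamma/2$, then every invariant fixed point with $X>0$ has $X\ge X_0$, where $X_0>0$ depends only on $k$ and $\gamma$.
\end{lemma}
\begin{proof}
Assume $X\le1$. We have $X(\BP(\nu))=\E\big[\frac1k\sum_i(L_i-\bar L)^2/\bar L\big]$. The event $\{\bar L\ge1-\gamma/4\}$ contributes at most $(e^{\rho X}-1)/(1-\gamma/4)$. On its complement the integrand is at most $k$. The complement has probability at most $16\gamma^{-2}\mathrm{Var}\,\bar L$, and
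\[\mathrm{Var}\,\bar L=\tfrac1k(e^{\rho X}-1)+\tfrac{k-1}k(e^{-\rho X/(k-1)}-1)=O(X^2).\]
Hence $X\le\frac{1-\gamma/2}{1-\gamma/4}X+O_{k,\gamma}(X^2)$.
\end{proof}

For independent standard Gaussians $N_1,\dots,N_k$ and $\mu\ge0$, define
\[
P=\Big(1+\sum_{i\ge2}e^{\sqrt\mu(N_i-N_1)-\mu}\Big)^{-1},\qquad H(\mu)=\E P .
\]
The next lemma is the usual Gaussian approximation, as in \cite{Sly}.

\begin{lemma}\label{clt}
Fix $k$. If $d\to\infty$, $d\lambda^2\to\rho$ and $X(\nu)\to X$, then $\Phi(\BP(\nu))\to H(\mu)$, where $\mu=\rho Xk/(k-1)$.
\end{lemma}
\begin{proof}
By symmetry, $\Phi(\BP(\nu))$ is the mean of $L_1/\sum_iL_i$ under $L_1\,d\pp$. Under this measure the Poisson process has intensity $d(1+\lambda\xi_1)\nu$. The vector $(\log L_i)_i$ is compound Poisson, with jumps $O_k(|\lambda|)\to0$. Its means are $\rho(\int\xi_1\xi_i\,d\nu-X/2)+o(1)$, and its covariances are $\rho\int\xi_i\xi_j\,d\nu+o(1)$. So $(\log L_i-\log L_1)_{i\ge2}$ converges in law to $(\sqrt\mu(N_i-N_1)-\mu)_{i\ge2}$.
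\end{proof}

\begin{lemma}\label{mono}
The function $H$ is nondecreasing and $kH(\mu)\le e^\mu$. For $\mu_0,\gamma'>0$ and $k\ge k_0(\mu_0,\gamma')$, the ratio $(kH(\mu)-1)/\mu$ is increasing on $\{\mu\ge\mu_0:H(\mu)\le1-\gamma'\}$.
\end{lemma}
\begin{proof}
Let $x$ be the posterior of a uniform label $I$ given $\sqrt\mu\,e_I+N$, and let $\Sigma=\mathrm{diag}(x)-xx^T$. Then $x(I)$ has the law of $P$, and $H=\E\|x\|^2=1-\E\,\mathrm{tr}\,\Sigma$. The formula for the derivative of the minimum mean squared error in a Gaussian channel \cite{PP} reads $H'=\E\,\mathrm{tr}\,\Sigma^2$. Keeping only the diagonal entries for the lower bound, and using $0\preceq\Sigma\preceq\mathrm{diag}(x)$ for the upper bound, we get
\[
\E[P(1-P)^2]\le H'\le H .
\]
Since $H(0)=1/k$, the first two claims follow. It remains to show that $\mu H'>H-1/k$ on the stated set.

Let $g=1-(1-P)^2$, viewed as a function of $N$. Then $\|\nabla g\|\le2\sqrt{2\mu}\,P(1-P)^2$ and $g(1-g)\le2P(1-P)^2$. The Gaussian inequality $\E|g-\E g|\le\sqrt{\pi/2}\,\E\|\nabla g\|$ \cite{Pis} gives
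\[
H(1-H)^2\le\E g\,(1-\E g)=\mathrm{Var}\,g+\E[g(1-g)]\le(2\sqrt{\pi\mu}+2)H'.
\]
So $\mu H'>H$ when $H\le1-\gamma'$ and $\mu$ exceeds a constant $\bar\mu(\gamma')$.

For $\mu\le\bar\mu$, the arithmetic-geometric mean inequality, applied to the sum in $P$, gives $\E P^2\le e^{6\bar\mu}/(k-1)^2$. Therefore $H'\ge H-2\E P^2\ge(1-O_{\gamma'}(1/k))H$. On the other hand, for $\mu\ge\mu_0$,
\[H-1/k\le(1-e^{-\mu})H\le\frac{1-e^{-\mu_0}}{\mu_0}\,\mu H.\]
The last fraction is less than $1$, so the claim holds for large $k$.
\end{proof}

\subsubsection{Conclusion}
Put $\gamma'=\gamma/10$, and let $\mu_0>0$ satisfy $(e^{\mu_0}-1)/\mu_0=1+\gamma/4$. Take $k\ge8/\gamma$ large enough for Lemma \ref{mono}.

A monotone function has at most countably many discontinuities. Choose continuity points $s_1\in(0,\gamma/8)$ and $s_2\in(\gamma/2,\gamma)$ of $\Phi_s$. Lemma \ref{sym} gives reachable invariant fixed points $\nu_1,\nu_2$ at these points, with $0<X(\nu_1)\le X(\nu_2)$. Their signal-to-noise ratios $\rho_l=(1+s_l)^2d\lambda^2$ satisfy $\rho_1\le1-\gamma/2$ and $\rho_2\le4$. In particular $\lambda\ne0$, and $\rho_2/\rho_1$ is at least a constant greater than $1$. Lemma \ref{gap} gives $X(\nu_1)\ge X_0$.

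We claim that $\Phi(\nu_2)>1-\gamma'$ when $d\ge d_0(k,\gamma)$. Otherwise, take a sequence of counterexamples with $d\to\infty$, along which $\rho_l$ and $X(\nu_l)$ converge. By Lemma \ref{clt}, the limits satisfy
\[
X_l=kH(\mu_l)-1,\qquad\mu_l=\frac{\rho_lX_lk}{k-1},\qquad H(\mu_2)\le1-\gamma'.
\]
Since $X_1\ge X_0$, we have $\mu_1>0$. Hence $0<\rho_1<\rho_2$ and $\mu_1<\mu_2$. Moreover,
\[\frac{kH(\mu_l)-1}{\mu_l}=\frac{k-1}{k\rho_l}.\]
For $l=1$ the right side is at least $1+\gamma/4$, so the bound $kH(\mu)\le e^\mu$ forces $\mu_1\ge\mu_0$. For $l=2$ the right side is smaller than for $l=1$. This contradicts Lemma \ref{mono}, and proves the claim.

Thus $\acc(\nu_2)\ge\Phi(\nu_2)>1-\gamma'$. Given a sample of the model $Q_\gamma$, set aside $h$ edges as in Lemma \ref{hold}. Apply Lemma \ref{amp}, with small $\zeta$, to the remaining graph. Extend each partition by one class, and try all assignments of labels to its classes. Along an infinite sequence of sizes, this w.h.p.\ yields a list containing a labelling with error fraction at most $2\gamma'$. Make every labelling balanced by moving as few vertices as possible. The error fraction of the good one is then at most $4\gamma'+o(1)$.

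It remains to select a member of the list. For a balanced labelling, let $S$ be $k$ times the joint distribution of true and assigned labels. It is doubly stochastic up to $o(1)$. With $\lambda'=(1+\gamma)\lambda$, an edge that was set aside has equal assigned labels at its ends with probability
\[\frac{1-\lambda'+\lambda'\|S\|_F^2}{k}+o(1).\]
Select the labelling with the most such edges if $\lambda>0$, and with the fewest if $\lambda<0$. By Hoeffding's inequality and a union bound over the list, it maximizes $\|S\|_F^2$ up to $o(1)$.

The good labelling has $\|S\|_F^2\ge(\mathrm{tr}\,S)^2/k\ge k(1-4\gamma')^2-o(1)$. By Birkhoff's theorem, every balanced labelling has accuracy at least $\|S\|_F^2/k-o(1)$. So the selected labelling has accuracy at least $1-8\gamma'-o(1)\ge1-\gamma$. \qed

\end{document}
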